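\documentclass{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\cyc}{\mathbf{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Jac}{\mathcal{J}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\FillRad}{\operatorname{FillRad}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\lip}{\operatorname{Lip}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rstr}{\:\mbox{\rule{0.1ex}{1.2ex}\rule{1.1ex}{0.1ex}}\:}

\begin{document}

\title[Continuous fillings and waists in Banach spaces]{Continuous isoperimetric fillings and waist inequalities in Banach spaces}
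\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}
We show that the isoperimetric inequality of Gromov \cite{Gromov} and Wenger \cite{Wenger} can be realized by fillings which vary
continuously in families of cycles. The constant depends neither on the number of parameters nor on the ambient space, which may be
any Banach space or any complete Busemann space. This answers a question of Guth and Liokumovich \cite{GL}. The same argument
extends Gromov's filling radius inequality to sweepouts by $k$-dimensional cycles, with a constant depending only on $k$.

\subsection{Statement of the main results}
Let $\I_k(X)$ be the group of $k$-dimensional integral currents of Ambrosio and Kirchheim \cite{AK} in a complete metric space $X$,
and let $\cyc_k(X)$ be the subgroup of cycles. Throughout, $k\geq 1$. Federer and Fleming \cite{FF} proved that each $T\in\cyc_k(\R^n)$
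bounds a current of mass at most $D\,\M(T)^{(k+1)/k}$. Gromov \cite{Gromov} made $D$ independent of $n$ and of the norm, and
Wenger \cite{Wenger} obtained the inequality for integral currents in all Banach spaces and in many non-linear spaces. In
CAT(0) spaces the optimal constant has recently been found \cite{OpenAI, Lytchak}.

These theorems treat one cycle at a time. Their proofs select balls, slices or minimizers, and the selections jump when the cycle
moves. In min-max theory and in the study of waists one has to fill a whole family of cycles, continuously in the flat topology.
The classical method \cite{Almgren} works by induction over the skeleta of the parameter space and loses a factor in every dimension.
Guth and Liokumovich conjectured that in $\R^n$ the loss is bounded by a constant $c(n)$, whatever the number of parameters
\cite[Conjecture 1.4]{GL}. They went on to ask whether $c(n)$ can be replaced by $c(k)$ and whether the statement extends to
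infinite dimensional Banach spaces, as in \cite{Gromov, Wenger}. Our first theorem gives a positive answer.

\begin{defn}
A conical bicombing on a metric space $(X,d)$ assigns to all $y,z\in X$ a constant speed geodesic $c_{yz}:[0,1]\to X$ from $y$ to $z$
in such a way that
\[
 d(c_{yz}(t),c_{y'z'}(t))\leq(1-t)\,d(y,y')+t\,d(z,z').
\]
\end{defn}

Banach spaces, their convex subsets, CAT(0) spaces, Busemann spaces and injective metric spaces all carry such bicombings.

\begin{thm}\label{thm:main}
For every $k\geq1$ there is a constant $C_k$ with the following property. Let $X$ be a Banach space or, more generally, a complete
metric space with a conical bicombing. Let $P$ be a compact metric space of finite covering dimension, and let $T:P\to\cyc_k(X)$ be
continuous in the flat topology. Then there is a map $S:P\to\I_{k+1}(X)$, continuous in the flat topology, such that
\[
 \partial S(x)=T(x)\qquad\text{and}\qquad \M(S(x))\leq C_k\,\M(T(x))^{\frac{k+1}{k}}\qquad\text{for all }x\in P.
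\]
\end{thm}

The masses of the cycles $T(x)$ may be unbounded and may concentrate at points, and the supports need not be compact.
A parametric inequality of a different kind, for mod $2$ cycles in a bounded domain and with explicit dependence on $\dim P$, was
proved for $0$-cycles in \cite{GL, Staffa}. It was aimed at the Weyl law for the volume spectrum, which is now known in all
dimensions \cite{Weyl}.

Our second theorem concerns waists. A continuous family of $k$-cycles in a closed oriented manifold $M$ is a \emph{sweepout}
if the cycles glue together to the fundamental class; see Section~\ref{sec:defs}. The fibers of a generic piecewise linear map
$M^n\to\R^{n-k}$ are an example. The filling radius $\FillRad(M)$ is the infimum of all $r$ for which the fundamental class
vanishes in the $r$-neighborhood of the image of $M$ under the embedding $y\mapsto d(y,\cdot)\in\ell^\infty(M)$.

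\begin{thm}\label{thm:waist}
For every $k\geq1$ there is a constant $c_k>0$ such that the following holds.
\begin{enumerate}
 \item[(i)] Every sweepout by $k$-cycles of a closed, connected, oriented Riemannian manifold $M$, of any dimension, satisfies
 \[
  \sup_x\M(T(x))\geq c_k\FillRad(M)^k.
 \]
 \item[(ii)] Every sweepout by $k$-cycles of the unit sphere of a finite dimensional normed space satisfies $\sup_x\M(T(x))\geq c_k$,
 where mass is measured with respect to the norm.
\end{enumerate}
\end{thm}

For $k=\dim M$, part (i) is the filling radius inequality of \cite{Gromov}. For smaller $k$, Gromov's method of iterated fillings
\cite[Appendix 1]{Gromov} gives constants which degenerate as $\dim M$ grows. If $M$ is essential over $\Z$, for instance
aspherical, then its systole is at most $6\FillRad(M)$ by \cite{Gromov}. So (i) bounds the systole by the $k$-th root of the largest
volume in any sweepout, with a constant that does not involve $\dim M$. Earlier waist inequalities for convex bodies and normed spaces,
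such as those in \cite{Klartag, AHK}, estimate the euclidean volume of a fiber or the volume of its neighborhoods. Part (ii) estimates
its $k$-volume in the norm itself.

We work with integer coefficients only, and our constants are far from optimal. The version for Hausdorff content, which is also
asked for in \cite{GL}, is not treated here.

\subsection{Outline of the proof}
Both theorems follow from Proposition~\ref{prop:deformation}. It provides deformations of the ambient space, depending continuously
on $x$, which make $T(x)$ arbitrarily small in the flat norm. To keep the number of parameters out of the estimates, we arrange that
every choice is made from a convex set. Local choices can then be averaged by a partition of unity at no cost.

In a Hilbert space, suitable objects to average are vector fields. The field $-\xi/|\xi|^k$, familiar from the monotonicity formula and
from the argument of Michael and Simon \cite{MS}, does not expand any $k$-plane. A sum of smoothed copies of it contracts a given cycle
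at a definite rate. Averaging vector fields over a parameter space goes back to the pull-tight procedure \cite{Pitts}.

In a Banach space this field may expand $k$-planes. We therefore pass to a Hilbert space by means of bump functions in $L^2$ and
return by means of barycenters, an idea taken from Besson, Courtois and Gallot \cite{BCG}. The return map is controlled only near the
image, at a scale which varies from point to point. After normalization, the scale at $y$ is roughly the largest $r$ for which
$B(y,r)$ carries the fraction $r^q$ of the mass. This resembles the choice of balls in \cite{Gromov, Wenger, Guth-balls}, but we take
$q$ much larger than $k$. The cycle is then very thin at its own scale and can be contracted without leaving the controlled region.
At scale $2^{-j}$ the return map loses a power of $j$. This is harmless because the motion there has size $2^{-j}$.

Finally, mass is not continuous in the flat topology. We therefore contract only the part of a cycle which survives all small flat
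perturbations, and we let the deformation sweep out little volume on \emph{every} current. The remaining error is removed by an
elementary construction whose constant is linear in $\dim P$. Since the error is as small as we please, this constant does not affect the result.

\medskip

Section~\ref{sec:currents} collects the facts about currents that we use and proves two lemmas on the flat topology.
Section~\ref{sec:deformation} constructs the deformations and deduces the theorems.

\section{Currents and the flat topology}\label{sec:currents}
Unless stated otherwise, $X$ is from now on a closed convex subset of a Banach space, with a base point $o\in X$. Balls $B(y,r)$ are
closed. The letters $C$ and $c$ denote positive constants which depend only on $k$ and may change from line to line.

\subsection{Definitions and known results}\label{sec:defs}
We follow the conventions of \cite{AK, Wenger}. In particular, the mass measure $\|S\|$ of a current is concentrated on a
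$\sigma$-compact set. For $S\in\I_k(X)$ and $T\in\cyc_k(X)$ put
\begin{align*}
 \F(S)&:=\inf\{\M(A)+\M(B): S=A+\partial B,\ A\in\I_k(X),\ B\in\I_{k+1}(X)\},\\
 \Fill(T)&:=\inf\{\M(B):\partial B=T,\ B\in\I_{k+1}(X)\}.
\end{align*}
Continuity of a family of currents always refers to $\F$. Mass is lower semicontinuous, and $\Fill(\partial S)\leq\F(S)$.
By \cite[Corollary 1.4]{Wenger},
\begin{equation}\label{eq:isop}
 \Fill(T)\leq C\,\M(T)^{\frac{k+1}{k}}\qquad\text{for all }T\in\cyc_k(X).
\end{equation}
Hence $\F$ and $\Fill$ induce the same topology on $\cyc_k(X)$.

We use the Slicing Theorem \cite[Theorems 5.6 and 5.7]{AK} in the following form. For $S\in\I_k(X)$, $y\in X$ and almost every $r$,
the current $S\rstr B(y,r)$ is integral, and its boundary differs from $(\partial S)\rstr B(y,r)$ by a current of mass at most
$\frac{d}{dr}\|S\|(B(y,r))$.

A Lipschitz map $f$ satisfies $\|f_\#S\|\leq\lip(f)^kf_\#\|S\|$, and $f_\#(S\rstr A)$ depends only on the restriction of $f$ to the
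Borel set $A$. Thus mass can be estimated with local Lipschitz constants. If $S$ has bounded support, the product $[0,1]\times S$ is an
integral current with boundary $[1]\times S-[0]\times S-[0,1]\times\partial S$. If $F$ is a Lipschitz homotopy and each
$F(t,\cdot)$ is $L$-Lipschitz, then
\begin{equation}\label{eq:homotopy}
 \M\big(F_\#([0,1]\times S)\big)\leq(k+1)L^k\int\lip(F(\cdot,y))\,d\|S\|(y),
\end{equation}
see \cite[Section 2.2]{Wenger}.

We call a family of maps $(f_x)$ into a closed convex set \emph{continuous} if the Lipschitz constants are uniformly bounded and
$x\mapsto f_x(y)$ is continuous for every $y$. Then $f_{x\#}S(x)$ is continuous whenever $S(x)$ is. For a fixed current with bounded
support this follows from \eqref{eq:homotopy}, applied to linear homotopies, and dominated convergence. The general case follows by
approximation. If $X$ is bounded and $T(x)$ is a continuous family of cycles, then $[0,1]\times T(x)$ is continuous as well.

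Now let $H$ be a Hilbert space. There the mass of a rectifiable current is its Hausdorff measure counted with multiplicity
\cite[Section 9]{AK}. All our vector fields on $H$ are smooth and bounded, with bounded derivative. Put
\[
 \dv_kV(\xi):=\sup\Big\{\sum_{i=1}^k\langle DV(\xi)e_i,e_i\rangle: e_1,\dots,e_k\text{ orthonormal}\Big\}.
\]
This is a sublinear function of $V$. Let $G(t,\cdot)=G_t$ be the flow of a field $V_t$ which is piecewise constant in $t$. The product of
the $k$ largest singular values of $DG_t(\xi)$ on any finite dimensional subspace is at most
$\Jac_t(\xi):=\exp\int_0^t\dv_kV_s(G_s\xi)\,ds$. For rectifiable currents $Z$ and $Q$ of dimensions $k$ and $k+1$, the area formula gives
\begin{equation}\label{eq:area}
\begin{gathered}
 \|G_{t\#}Z\|\leq G_{t\#}(\Jac_t\|Z\|),\qquad \|G_{t\#}Q\|\leq G_{t\#}\big(\Jac_t^{(k+1)/k}\|Q\|\big),\\
 \M\big(G_\#([0,t]\times Z)\big)\leq\int\!\!\int_0^t|\partial_sG_s(\xi)|\,\Jac_s(\xi)\,ds\,d\|Z\|(\xi).
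\end{gathered}
\end{equation}

Lastly we recall Almgren's gluing construction \cite{Almgren}; see also \cite{Guth-minimax, GL}. Let $K$ be a compact Lipschitz
neighborhood retract in a finite dimensional normed space, $P$ a finite simplicial complex, and $T:P\to\cyc_k(K)$ continuous. On a fine
subdivision of $P$, the restriction of $T$ to the vertices extends to a chain map of degree $k$ which takes the simplices of positive
dimension to currents of small mass. This defines homomorphisms $T_*:H_j(P;\Z)\to H_{j+k}(K;\Z)$. They are natural under Lipschitz maps
and invariant under homotopies of $T$. They vanish if $\sup_x\Fill(T(x))$, computed in $K$, is less than a positive constant depending on
$K$ and $\dim P$. If $K$ is a closed oriented manifold, $T$ is a \emph{sweepout} when the fundamental class lies in the image of $T_*$.

\subsection{Fillings with a constant linear in the number of parameters}
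Write $h_\tau(y):=o+\tau(y-o)$ for $\tau\in[0,1]$. The operator $h_{\tau\#}$ commutes with $\partial$ and increases none of $\M$, $\F$,
$\Fill$. It is the identity for $\tau=1$, and for $\tau=0$ it vanishes on currents of positive dimension. Differences of these operators
will serve as a partition of unity for integral currents.

\begin{lem}\label{lem:crude}
Let $P$ be a compact metric space of covering dimension at most $p$, and let $R:P\to\cyc_k(X)$ be continuous. Then there is a continuous
$S:P\to\I_{k+1}(X)$ with $\partial S(x)=R(x)$ and $\M(S(x))\leq8(p+1)\Fill(R(x))$ for all $x$.
\end{lem}

\begin{proof}
Put $f(x):=\Fill(R(x))$. On the open set $\{f>0\}$ choose a locally finite partition of unity $t_1,t_2,\dots$ of multiplicity at most
$p+1$, and points $x_i$, such that
\[
 \Fill(R(x)-R(x_i))\leq\frac{f(x)}{4(p+1)}\qquad\text{whenever }t_i(x)>0.
\]
Choose fillings $Q_i$ of $R(x_i)$ with $\M(Q_i)\leq\frac32f(x_i)$. Then $\M(Q_i)\leq2f(x)$ whenever $t_i(x)>0$. With
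$\tau_i:=t_1+\dots+t_i$ define
\[
 S_1(x):=\sum_i\big(h_{\tau_i(x)\#}-h_{\tau_{i-1}(x)\#}\big)Q_i
\]
if $f(x)>0$, and $S_1(x):=0$ otherwise. We have $\M(S_1(x))\leq4(p+1)f(x)$, so $S_1$ is continuous on all of $P$. Where $f>0$,
\[
 R(x)-\partial S_1(x)=\sum_i\big(h_{\tau_i(x)\#}-h_{\tau_{i-1}(x)\#}\big)(R(x)-R(x_i)).
\]
Hence $\Fill(R(x)-\partial S_1(x))\leq f(x)/2$. Repeat the construction with $R-\partial S_1$ in place of $R$, and so on. The series
$S_1+S_2+\dots$ converges uniformly in mass, and its sum has the required properties.
\end{proof}

\subsection{The essential part of a cycle}
Let $T\in\cyc_k(X)$ and $\sigma>0$. For a continuous weight $W:X\to[\frac18,1]$ and for $y\in X$ define
\begin{align*}
 \E_\sigma(T,W)&:=\inf_Q\Big\{\int W\,d\|T+\partial Q\|+\sigma^{-1}\M(Q)\Big\},\\
 e_\sigma(T,y)&:=\inf_Q\int\exp\Big(-\frac{|z-y|}{2\sigma}\Big)\,d\big(\|T+\partial Q\|+\sigma^{-1}\|Q\|\big)(z),
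\end{align*}
where $Q$ ranges over $\I_{k+1}(X)$. Unlike mass, $e_\sigma$ is continuous in $T$:
\begin{equation}\label{eq:e-lip}
 |e_\sigma(T,y)-e_\sigma(T',y)|\leq\sigma^{-1}\Fill(T-T').
\end{equation}

\begin{lem}\label{lem:essential}
There is $\gamma=\gamma(k)>0$ such that the infimum defining $\E_\sigma(T,W)$ is approached by currents $Q$ with
\[
 \spt(T+\partial Q)\subset\{y\in X: e_\sigma(T,y)\geq\gamma\sigma^k\}.
\]
\end{lem}

The first half of the proof is the growth argument of \cite[Section 3]{Wenger}.

\begin{proof}
By scaling, let $\sigma=1$. Write $\Phi(Q):=\int W\,d\|T+\partial Q\|+\M(Q)$. The group $\I_{k+1}(X)$ is complete for the norm
$\M(R)+\M(\partial R)$. By Ekeland's variational principle there are currents $Q$ with $\Phi(Q)$ arbitrarily close to the infimum and
\begin{equation}\label{eq:ekeland}
 \Phi(Q)\leq\Phi(Q+R)+\tfrac1{16}(\M(R)+\M(\partial R))\qquad\text{for all }R\in\I_{k+1}(X).
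\end{equation}
Put $T':=T+\partial Q$, fix $y\in\spt T'$, and write $B_r:=B(y,r)$ and $\beta(r):=\|T'\|(B_r)$.

We first show that $\beta(1)\geq c$. If $\beta'\geq c\beta^{(k-1)/k}$ almost everywhere on $(0,1)$, this follows by integration.
Otherwise there is $r<1$ at which the Slicing Theorem applies and $\beta'(r)<c\beta(r)^{(k-1)/k}$. If $c$ is small, then
$\partial(T'\rstr B_r)$ has a filling $S$ with $\M(S)\leq\beta(r)/34$. For $k\geq2$ this follows from \eqref{eq:isop}. For $k=1$ the
slice has mass less than $1$ and vanishes. Again by \eqref{eq:isop}, there is $R$ with $\partial R=S-T'\rstr B_r$ and
$\M(R)\leq C\beta(r)^{(k+1)/k}$. Inserting $R$ in \eqref{eq:ekeland} gives $\beta(r)\leq17(\M(S)+\M(R))$. Hence
$\beta(r)\leq C\beta(r)^{(k+1)/k}$, and $\beta(1)\geq\beta(r)\geq c$.

Now let $Q_1\in\I_{k+1}(X)$ be arbitrary. Put $T_1:=T+\partial Q_1$ and $\alpha(r):=(\|Q\|+\|Q_1\|)(B_r)$. Apply \eqref{eq:ekeland} to
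$R=(Q_1-Q)\rstr B_r$. Since $\partial R$ differs from $(T_1-T')\rstr B_r$ by a current of mass at most $\alpha'(r)$, we get
\[
 \|T'\|(B_r)+15\|Q\|(B_r)\leq17\big(\|T_1\|(B_r)+\|Q_1\|(B_r)+\alpha'(r)\big)
\]
for almost every $r$. Integrate against $\frac12e^{-r/2}dr$ and write $g(z):=e^{-|z-y|/2}$. The integral of $\alpha'$ is at most
$\frac12\int g\,d(\|Q\|+\|Q_1\|)$, so the contribution of $Q$ is absorbed by the left side. This leaves
\[
 e^{-1/2}\beta(1)\leq\int g\,d\|T'\|\leq26\int g\,d(\|T_1\|+\|Q_1\|).
\]
Taking the infimum over $Q_1$ proves the lemma.
\end{proof}

\section{Deformation of families and proofs of the main results}\label{sec:deformation}
Most of this section is devoted to the following proposition. Its parameter space may have infinite dimension.

\begin{prop}\label{prop:deformation}
Let $X$ be a bounded closed convex subset of a Banach space, $P$ a compact metric space, $T:P\to\cyc_k(X)$ continuous, and
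$m,\varepsilon>0$. Then there is a continuous family of Lipschitz maps $F_x:[0,1]\times X\to X$, $x\in P$, with $F_x(0,y)=y$, such that
\begin{enumerate}
 \item[(i)] $|F_x(t,y)-y|\leq Cm^{1/k}$ for all $x,t,y$;
 \item[(ii)] $\M\big(F_{x\#}([0,1]\times Z)\big)\leq Cm^{1/k}\M(Z)$ for all $x$ and all $Z\in\I_k(X)$;
 \item[(iii)] $\Fill\big(F_x(1,\cdot)_\#T(x)\big)<\varepsilon$ for all $x$ with $\M(T(x))\leq m$.
\end{enumerate}
The constant $C$ depends only on $k$.
\end{prop}

\subsection{Contracting vector fields}
In the next lemma, $\gamma$ is the constant of Lemma~\ref{lem:essential}.

\begin{lem}\label{lem:field}
There is $\gamma_1=\gamma_1(k)>0$ with the following property. Let $A$ be a subset of a Hilbert space $H$, let $0<\sigma\leq\rho$ and
$0<\theta\leq1$, and let $\nu$ be a finite Borel measure on $H$. Suppose that
\begin{enumerate}
 \item[(a)] $\int\exp(-|\xi-b|/2\sigma)\,d\nu(\xi)\geq\gamma\sigma^k/4$ for all $b\in A$;
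 \item[(b)] $\nu(B(b,3\rho))\leq(\gamma_1\theta\rho)^k$ for all $b\in A$;
 \item[(c)] $\nu(H)\exp(-\rho/2\sigma)\leq\gamma\sigma^k/8$.
\end{enumerate}
Then there is a vector field $V$, supported in the closed $\rho$-neighborhood of $A$, such that $|V|\leq\theta\rho$ and $\dv_kV\leq\theta$
everywhere, and $\dv_kV\leq-3$ on $B(b,\sigma)$ for all $b\in A$.
\end{lem}

\begin{proof}
The integral in (a) equals $\int_0^\infty\nu(B(b,r))e^{-r/2\sigma}dr/2\sigma$. By (a) and (c), there is therefore $c'=c'(k)>0$ such that
every $b\in A$ has a radius $r\in[\sigma,\rho]$ with $\nu(B(b,r))\geq c'r^k$. Let $r(b)$ be the largest such radius. Put $\nu':=\nu/c'$ and
$d:=\gamma_1\theta\rho/(c')^{1/k}$, and take $\gamma_1$ so small that $d\leq\rho/12$. By (b), $r(b)\leq d$ and
\[
 \nu'(B(b,R))\leq\min\{R,d\}^k\qquad\text{for }r(b)<R\leq3\rho.
\]
By the Vitali covering lemma there are disjoint balls $B(b_i,r_i)$, with $b_i\in A$ and $r_i=r(b_i)$, such that the balls $B(b_i,5r_i)$
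cover $A$. Their number is finite, because each has $\nu'$-measure at least $\sigma^k$.

Fix $\xi\in H$ and put $d_i:=(r_i^2+|\xi-b_i|^2)^{1/2}$. For $R\leq\rho$, the balls with $r_i\leq R$ and $|\xi-b_i|\leq R$ all lie within
distance $3R$ of the center of any one of them. Hence
\begin{equation}\label{eq:packing}
 \sum_{r_i\leq R,\ |\xi-b_i|\leq R}r_i^k\leq\min\{3R,d\}^k\qquad\text{for }R\leq\rho.
\end{equation}
Fix a smooth $\zeta:\R\to[0,1]$ which equals $1$ on $(-\infty,\frac12]$ and $0$ on $[1,\infty)$, and define
\[
 v_i(\xi):=-\zeta(|\xi-b_i|/\rho)\,(r_i/d_i)^k\,(\xi-b_i).
\]
Then $|v_i|\leq r_i^kd_i^{1-k}$. By \eqref{eq:packing}, the indices with $R/2<d_i\leq R\leq d$ contribute at most $CR$ to $\sum|v_i(\xi)|$,
and those with $d_i>d$ contribute at most $d$. Summing over $R=d,d/2,\dots$ gives $\sum|v_i|\leq Cd$.

The trace of the derivative of $-(r_i/d_i)^k(\xi-b_i)$ over any $k$-plane is at most
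$-k(r_i/d_i)^k(1-|\xi-b_i|^2/d_i^2)=-k(r_i/d_i)^{k+2}$. Thus, on $B(b_i,\rho)$,
\[
 \dv_kv_i\leq-k\,\zeta(|\xi-b_i|/\rho)\,(r_i/d_i)^{k+2}+C(r_i/\rho)^k.
\]
By \eqref{eq:packing}, $\dv_k\sum v_i\leq C(d/\rho)^k$ everywhere, and $\dv_k\sum v_i\leq-c+C(d/\rho)^k$ on each ball $B(b_i,6r_i)$.
With this $c$, the field $V:=\frac4c\sum v_i$ has the desired properties once $\gamma_1$ is small enough.
\end{proof}

\subsection{Passage to a Hilbert space}
We now fix $X,P,T,m,\varepsilon$ as in Proposition~\ref{prop:deformation}. By rescaling we may give $m$ any value. We take it to be a
constant $m(k)\leq1$, which will be specified in the proof of Lemma~\ref{lem:flow}. The constants $C$ and $c$ below do not depend on this
choice. The set $P_0:=\{x:\M(T(x))\leq m\}$ is compact, and we may assume that $T$ does not vanish identically on it.

Let $J$ be an integer which is large in terms of $k$, $\varepsilon$ and $\diam X$. For $0\leq j\leq J$ and $0\leq n\leq N:=3(k+1)J$ put
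\[
 s_j:=2^{-j},\qquad a_j:=\frac{s_j}{j+1},\qquad\sigma_n:=8^{n-N}4^{-J},\qquad\delta:=\sigma_0^{k+2}.
\]
Then $\sigma_0=2^{-(9k+11)J}$. With $q:=k(k+2)(9k+11)+1$ we have $s_J^q=2^{-J}\delta^k$.

Choose finitely many points $x_v\in P_0$ and continuous functions $t_v:P\to[0,1]$ such that $\sum t_v\leq1$, with equality on $P_0$, and
\begin{equation}\label{eq:close}
 \Fill(T(x)-T(x_v))<\delta^{k+2}\qquad\text{whenever }t_v(x)>0.
\end{equation}
Define the measures
\[
 \mu:=\sum_v\|T(x_v)\|,\qquad\mu_x:=\sum_vt_v(x)\|T(x_v)\|.
\]
Then $\mu_x(X)\leq m$, and $\mu_x$ has a density $g_x\leq1$ with respect to $\mu$ which is pointwise continuous in $x$.
Let $\vartheta(t):=\min\{1,(2-t)_+\}$. For $y\in X$ define $u_j(y)\in L^2(\mu)$ by
\begin{align*}
 u_j(y)(z)&:=\vartheta\Big(\frac{|y-z|}{s_j}\Big)\,\kappa_j(z)\,\sqrt{\frac{g_x(z)}{ms_j^q}},\qquad\text{where}\\
 \kappa_j(z)&:=\vartheta\Big(\frac1{m(16s_j)^q}\int\vartheta\Big(\frac{|z-z'|}{6s_j}\Big)\,d\mu_x(z')\Big).
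\end{align*}
Let $H$ be the orthogonal sum of $J+1$ copies of $L^2(\mu)$, with elements $\xi=(\xi_0,\dots,\xi_J)$, and set
\[
 \varphi(y):=(a_0u_0(y),\dots,a_Ju_J(y)),\qquad L_j(\xi):=\max_{0\leq i\leq j}\frac{|\xi_i|}{a_i},\qquad L_{-1}:=0.
\]
The function $L_j$ is $a_j^{-1}$-Lipschitz. The maps $\kappa_j$, $u_j$ and $\varphi$ depend on $x$, which we suppress in the notation.

\begin{lem}\label{lem:model}
For every $x\in P$ the following holds.
\begin{enumerate}
 \item[(i)] $|u_j|\leq C$ and $\lip(u_j)\leq C/s_j$. The maps $\varphi$ form a continuous family, with $|\varphi|\leq C$ and $\lip(\varphi)\leq C$.
 \item[(ii)] If $u\in L^2(\mu)$ and $|u|\geq\frac12$, then $\mu_x(\{y:|u_j(y)-u|\leq\frac18\})\leq Cms_j^q$.
 \item[(iii)] If $x\in P_0$, there is $Q^\flat\in\I_{k+1}(X)$ with $\M(Q^\flat)\leq2\delta$ such that $T^\flat:=T(x)+\partial Q^\flat$ has mass
 at most $2$ and $L_J\circ\varphi\geq1$ on $\spt T^\flat$.
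\end{enumerate}
\end{lem}

\begin{proof}
If $\kappa_j(z)>0$, then $\mu_x(B(z,6s_j))\leq2m(16s_j)^q$. So the set $B(y,2s_j)\cap\{\kappa_j>0\}$, outside of which $u_j(y)$ vanishes,
has $\mu_x$-measure at most $Cms_j^q$. This gives the bounds on $u_j$. Those on $\varphi$ follow because $\sum(j+1)^{-2}<\infty$.
Continuity in $x$ follows by dominated convergence.

If $y$ and $y'$ both belong to the set in (ii), then $\langle u_j(y),u_j(y')\rangle>0$, and so $|y-y'|\leq4s_j$. Moreover there is
$z\in B(y,2s_j)$ with $\kappa_j(z)>0$. The set is thus contained in $B(z,6s_j)$, which proves (ii).

For (iii), apply Lemma~\ref{lem:essential} with $\sigma=\delta$ and $W=1$. As $\E_\delta(T(x),1)\leq m\leq1$, we obtain $Q^\flat$ with the stated
mass bounds and with $e_\delta(T(x),y)\geq\gamma\delta^k$ for all $y\in\spt T^\flat$. For such $y$, \eqref{eq:close} gives
$\int\exp(-|z-y|/2\delta)\,d\|T(x_v)\|\geq\gamma\delta^k-\delta^{k+1}$ whenever $t_v(x)>0$. Averaging over $v$ we find, for large $J$,
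\[
 \mu_x(B(y,s_J))\geq\gamma\delta^k-\delta^{k+1}-\exp(-s_J/2\delta)\geq ms_J^q.
\]
Let $j$ be the least index with $\mu_x(B(y,s_j))\geq ms_j^q$. Then $\mu_x(B(y,16s_j))\leq m(16s_j)^q$, by minimality if $j\geq4$ and
because $\mu_x(X)\leq m$ otherwise. Hence $\kappa_j=1$ on $B(y,s_j)$, and $|u_j(y)|\geq1$.
\end{proof}

We next construct the way back to $X$. To $u\in L^2(\mu)$ we associate the measure
\[
 d\omega_j(u)(z):=256\,\Big(\|u\|_{L^2(B(z,4s_j),\mu)}-\tfrac1{16}\Big)_+\,u(z)^2\,d\mu(z).
\]
Write $|\omega|$ for the total variation of a measure $\omega$. Then
\begin{equation}\label{eq:omega-lip}
 |\omega_j(u)-\omega_j(u')|\leq C(|u|+|u'|)^2|u-u'|.
\end{equation}
Suppose that $|u-u_j(y)|\leq\frac1{16}$. Since $u_j(y)$ vanishes outside $B(y,2s_j)$,
\begin{equation}\label{eq:omega-loc}
 \omega_j(u)\text{ is concentrated on }B(y,6s_j),\quad\text{and}\quad|\omega_j(u)|\geq1\text{ if }|u_j(y)|\geq\tfrac14.
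\end{equation}
Indeed, in the latter case $u$ has norm at least $\frac3{16}$ on $B(y,2s_j)$, and the measure of this ball is at least
$256\cdot\frac18\cdot(\frac3{16})^2$.

For a finite positive measure $\omega$ which is absolutely continuous with respect to $\mu$, put
\[
 A_\omega(y):=y+\frac1{\max\{1,|\omega|\}}\int(z-y)\,d\omega(z)\in X.
\]
The map $A_\omega$ is $1$-Lipschitz, and it is constant if $|\omega|\geq1$. If $\omega$ and $\omega'$ are concentrated on a ball of radius $r$
which contains $y$, then $A_\omega(y)$ lies in this ball and
\begin{equation}\label{eq:A-lip}
 |A_\omega(y)-A_{\omega'}(y)|\leq4r|\omega-\omega'|.
\end{equation}
Define $\psi:H\to X$ and $f_j:X\to X$ by
\begin{align*}
 \psi(\xi)&:=A_{\omega_0(\xi_0/a_0)}\circ\dots\circ A_{\omega_J(\xi_J/a_J)}(o),\\
 f_j(y)&:=A_{\omega_0(u_0(y))}\circ\dots\circ A_{\omega_j(u_j(y))}(y),\qquad f_{-1}(y):=y.
\end{align*}
Let $B_H\subset H$ be a ball around $0$, of radius depending only on $k$, which contains the $1$-neighborhoods of all the sets $\varphi(X)$.

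\begin{lem}\label{lem:return}
For every $x\in P$ the following holds.
\begin{enumerate}
 \item[(i)] $|f_j-f_{j-1}|\leq6s_j$ and $\lip(f_j)\leq C(j+1)$ for $0\leq j\leq J$.
 \item[(ii)] If $|u_l(y)|\geq\frac14$, then $\psi(\varphi(y))=f_J(y)$. Moreover, on $B(\varphi(y),a_l/16)$ the map $\psi$ is $C(l+1)^2$-Lipschitz
 and takes values in $B(y,6)$.
 \item[(iii)] On $B_H$ the map $\psi$ is Lipschitz with constant $C\,16^J\diam X$.
\end{enumerate}
\end{lem}

\begin{proof}
The first bound in (i) holds because $A_{\omega_j(u_j(y))}(y)\in B(y,6s_j)$. For the second, let $y'$ be so close to $y$ that
$y'\in B(y,6s_J)$ and $|u_i(y')-u_i(y)|\leq\frac1{16}$ for all $i$. By \eqref{eq:omega-loc}, in the compositions defining $f_j(y)$ and $f_j(y')$
the map with index $i$ is applied to a point of $B(y,6s_i)$. By \eqref{eq:omega-lip} and \eqref{eq:A-lip}, changing the measure at this
index changes the result by at most $Cs_i|u_i(y)-u_i(y')|\leq C|y-y'|$. Since $X$ is convex, the local bound is global.

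In (ii), every $\xi\in B(\varphi(y),a_l/16)$ satisfies $|\xi_i/a_i-u_i(y)|\leq\frac1{16}$ for $i\leq l$. By \eqref{eq:omega-loc} the map with
index $l$ is constant. Hence
\[
 \psi(\xi)=A_{\omega_0(\xi_0/a_0)}\circ\dots\circ A_{\omega_l(\xi_l/a_l)}(y)\in B(y,6),
\]
and $\psi(\varphi(y))=f_l(y)=f_J(y)$. As before, the Lipschitz constant is at most $\sum_{i\leq l}Cs_i/a_i\leq C(l+1)^2$.
For (iii), \eqref{eq:omega-lip} and \eqref{eq:A-lip} with $r=\diam X$ give the bound $C\diam X\sum_ja_j^{-3}$.
\end{proof}

\subsection{Contraction in the Hilbert space}
For $n\geq1$ put
\[
 \ell_n:=\frac1{20n^2},\qquad\lambda_1:=\frac9{10},\qquad\lambda_{n+1}:=\lambda_n-3\ell_n,\qquad\theta_{n,j}:=\frac{2^{-j}}{100n^2}.
\]
Note that $\lambda_n>\frac12$ for all $n$. We divide the time interval $[0,t_*]$, where $t_*:=N(J+1)$, into \emph{rounds} $n=1,\dots,N$.
Each round consists of \emph{stages} of unit duration, of \emph{levels} $j=J,J-1,\dots,0$ in this order. Each stage is divided into
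\emph{steps} of duration $\sigma_0$. We call a flow $(G_t)$ on $H$ \emph{admissible} if its vector field $V$ is independent of time
during each step and if, in the stage $(n,j)$,
\begin{equation}\label{eq:admissible}
 \spt V\subset\{|\xi_j|\geq(\lambda_n-2\ell_n)a_j\},\qquad|V|\leq\theta_{n,j}\ell_na_j,\qquad\dv_kV\leq\theta_{n,j}.
\end{equation}
The fields satisfying \eqref{eq:admissible} form a convex set which contains $0$ and does not depend on $x$.
Since $\sum\theta_{n,j}\leq\frac1{25}$, an admissible flow has $\Jac_t\leq2$ and $\Jac_t^{(k+1)/k}\leq2$.

\begin{lem}\label{lem:trajectories}
Let $(G_t)$ be admissible, possibly only up to some time, and let $\xi\in H$.
\begin{enumerate}
 \item[(i)] The stages of levels $\geq j$ move $\xi$ along a total length of at most $\ell_na_j/50$ in round $n$, and of at most $a_j/500$ in all
 rounds together.
 \item[(ii)] If $L_j(\xi)<\frac14$, then no stage of level $\leq j$ moves $\xi$.
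 \item[(iii)] If $L_j(\xi)\geq1$, or if some stage of level $\leq j$ has moved $\xi$ before round $n$, then
 $L_j(G_t\xi)\geq\lambda_n+\ell_n$ at the start of round $n$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows by summing the bounds on $|V|$. In (ii), as long as only levels $>j$ have moved $\xi$, we have
$L_j(G_t\xi)<\frac14+\frac1{500}$. The point therefore lies outside the supports of all fields of level $\leq j$.

We prove (iii) by induction on $n$. It holds for $n=1$ because $\lambda_1+\ell_1\leq1$. Suppose first that some level $i\leq j$ moves $\xi$ in
round $n$. Then the last step of this round which moves $\xi$ has such a level. A flow preserves the support of its field, so at the end of
the round $L_j\geq\lambda_n-2\ell_n\geq\lambda_{n+1}+\ell_{n+1}$. If no such level moves $\xi$ in round $n$, then $L_j$ changes by at most
$\ell_n/50$ during the round, and the claim follows from the induction hypothesis.
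\end{proof}

\begin{lem}\label{lem:flow}
There is a continuous family of admissible flows $(G^x_t)$, $x\in P$, such that
$\Fill\big(G^x_{t_*\#}\varphi_\#T(x)\big)\leq C4^{-N}$ for all $x\in P_0$.
\end{lem}

\begin{proof}
We construct the flows step by step. At any time $t$ we write $Z(x):=G^x_{t\#}\varphi_\#T(x)$. This is a continuous family of cycles in $H$.
Let $C_0=C_0(k)$ be an upper bound for $\lip(\varphi)^k$. We will arrange that, at the end of round $n$,
\begin{equation}\label{eq:decay}
 \E_{\sigma_n}(Z(x),1)\leq C_0m4^{-n}\qquad\text{for all }x\in P_0.
\end{equation}
At time $0$ this holds with $n=0$. For $n=N$ it implies the lemma, by \eqref{eq:isop} and $\sigma_N\leq1$.

Suppose that round $n-1$ is complete. Let $w_n:\R\to[\frac18,1]$ be the continuous function which equals $1$ below $\lambda_n-\ell_n$, equals
$\frac18$ above $\lambda_n$, and has affine logarithm in between. Put $W_j:=w_n\circ L_j$, so that $W_{-1}=1$. During the round, the weight
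will be raised from $W_J$ to $W_{-1}$.

\smallskip
\emph{Start of the round.} Let $x\in P_0$ and $\sigma=\sigma_{n-1}$. By Lemma~\ref{lem:model}(iii) and Lemma~\ref{lem:trajectories}(iii),
the cycle $G^x_{t\#}\varphi_\#T^\flat$ is supported in $\{L_J\geq\lambda_n+\ell_n\}$. It has mass at most $C$, and it differs from $Z(x)$ by the
boundary of a current of mass at most $C\delta$. So every $\xi$ with $L_J(\xi)<\lambda_n$ satisfies
\[
 e_\sigma(Z(x),\xi)\leq C\exp(-\ell_na_J/2\sigma)+C\delta/\sigma<\gamma\sigma^k.
\]
The last inequality holds for large $J$ because $\ell_na_J/\sigma\geq c\,2^JJ^{-3}$, $\sigma\geq2^{-CJ}$ and $\delta\leq\sigma^{k+2}$.
By Lemma~\ref{lem:essential}, $\E_{\sigma_{n-1}}(Z(x),1)$ is therefore approached by currents $Q$ such that $W_J=\frac18$ on
$\spt(Z(x)+\partial Q)$. As $\sigma_n=8\sigma_{n-1}$, we get
\begin{equation}\label{eq:start}
 \E_{\sigma_n}(Z(x),W_J)\leq\tfrac18\,\E_{\sigma_{n-1}}(Z(x),1)\leq\tfrac12C_0m4^{-n}.
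\end{equation}

From now on let $\sigma=\sigma_n$. When the time $\tau\in[0,1]$ has elapsed in the stage $(n,j)$, we use the weight
$W:=W_j^{1-\tau}W_{j-1}^\tau$. We claim that the fields can be chosen so that, for $x\in P_0$, each step of this stage increases
$\E_\sigma(Z(x),W)$ by a factor of at most $\exp(4\theta_{n,j}\sigma_0)$. The product of these factors over the round is less than $2$.
By \eqref{eq:start}, the claim implies \eqref{eq:decay}. In proving it for a given step we may assume it for the earlier ones, so that
\begin{equation}\label{eq:during}
 \E_\sigma(Z(x),1)\leq8\,\E_\sigma(Z(x),W)\leq8C_0m4^{-n}\qquad\text{for all }x\in P_0.
\end{equation}

\smallskip
\emph{A field for a single parameter.} Fix $x\in P_0$. Put $\theta:=\theta_{n,j}$, $\rho:=\ell_na_j/12$, and
\begin{align*}
 \Omega&:=\{\xi:|\xi_j|\geq(\lambda_n-\ell_n)a_j,\ L_{j-1}(\xi)\leq\lambda_n\},\\
 A(x)&:=\{b\in\Omega:e_\sigma(Z(x),b)\geq\gamma\sigma^k/2\}.
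\end{align*}
Outside $\Omega$ we have $W_j=W_{j-1}$. We wish to apply Lemma~\ref{lem:field} to $A(x)$, and we have two measures at our disposal.

By \eqref{eq:during} there is $Q$ such that $\nu_1:=\|Z(x)+\partial Q\|+\sigma^{-1}\|Q\|$ has total mass at most $Cm4^{-n}$. This measure
satisfies hypothesis (a) by the definition of $e_\sigma$.

The second measure is
\[
 \nu_2:=\sum_vt_v(x)\,\|G^x_{t\#}\varphi_\#T(x_v)\|\leq C\,(G^x_t\circ\varphi)_\#\mu_x.
\]
By \eqref{eq:close}, each cycle occurring in this sum differs from $Z(x)$ by the boundary of a current of mass at most $C\delta^{k+2}$.
Hence $\nu_2$ also satisfies (a) when $J$ is large. We claim that
\[
 \nu_2(B(b,3\rho))\leq Cms_j^q\qquad\text{for all }b\in\Omega.
\]
Indeed, suppose that $G^x_t(\varphi(y))\in B(b,3\rho)$. Only levels $\geq j$ have acted in the present round. By Lemma~\ref{lem:trajectories}(i),
the trajectory of $\varphi(y)$ satisfied $L_{j-1}\leq\lambda_n+\ell_n/4+\ell_n/50<\lambda_n+\ell_n$ at the start of the round. By
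Lemma~\ref{lem:trajectories}(iii), it has never been moved by a level $<j$. Its length is thus at most $a_j/500$, and
$|u_j(y)-b_j/a_j|\leq\frac1{500}+\frac{\ell_n}4\leq\frac18$. Since $|b_j|/a_j\geq\frac12$, Lemma~\ref{lem:model}(ii) gives the claim.

For one of the two measures, all the balls $B(b,3\rho)$ with $b\in A(x)$ therefore have measure at most
\[
 Cm\min\{4^{-n},2^{-jq}\}\leq Cm\,2^{-n}2^{-jq/2}.
\]
On the other hand $(\gamma_1\theta\rho)^k\geq c\,n^{-4k}2^{-3kj}$, and $q\geq6k$. We now fix $m=m(k)$ so small that hypothesis (b) follows for
all $n$ and $j$. Hypothesis (c) and the inequality $\sigma\leq\rho$ hold for large $J$, since $\rho/\sigma\geq c\,2^JJ^{-3}$.
Lemma~\ref{lem:field} yields a field $\tilde V_x$ which satisfies \eqref{eq:admissible} and has $\dv_k\tilde V_x\leq-3$ on $B(b,\sigma)$ for all
$b\in A(x)$.

\smallskip
\emph{Averaging.} For $x\in P$ put $E(x):=\{\xi:e_\sigma(Z(x),\xi)\geq\gamma\sigma^k\}$. By \eqref{eq:e-lip}, each $x'\in P_0$ has a
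neighborhood on which $E(x)\cap\Omega\subset A(x')$. Cover $P_0$ by the neighborhoods of finitely many points $x'_i$. Choose subordinate
continuous functions $\chi_i\geq0$ with $\sum\chi_i\leq1$ on $P$ and $\sum\chi_i=1$ on $P_0$. For the present step we use the field
\[
 V_x:=\sum_i\chi_i(x)\,\tilde V_{x'_i}.
\]
It satisfies \eqref{eq:admissible}, and its flow forms a continuous family. If $x\in P_0$, then $\dv_kV_x\leq-3$ on $B(b,\sigma)$ for all
$b\in E(x)\cap\Omega$.

\smallskip
\emph{Proof of the claim.} Let $x\in P_0$. Let $\Gamma$ be the flow of $V_x$ for time $\sigma_0$, let $\Jac$ be the corresponding factor in
\eqref{eq:area}, and let $W$ and $W'$ be the weights before and after the step. The function $\log W'$ is $3/(\ell_na_j)$-Lipschitz, so
$W'\circ\Gamma\leq e^{3\theta\sigma_0}W'$. At a point outside $\Omega$ we have $W'=W$ and $\Jac\leq e^{\theta\sigma_0}$. At a point
$\xi\in E(x)\cap\Omega$ we have $W'\leq8^{\sigma_0}W$ and $\Jac\leq e^{-3\sigma_0}$, because the trajectory stays in $B(\xi,\sigma)$. In both cases,
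\[
 (W'\circ\Gamma)\,\Jac\leq e^{4\theta\sigma_0}W\qquad\text{on }E(x).
\]
Also $\Jac^{(k+1)/k}\leq e^{2\theta\sigma_0}$ everywhere. By Lemma~\ref{lem:essential}, $\E_\sigma(Z(x),W)$ is approached by currents $Q$ with
$\spt(Z(x)+\partial Q)\subset E(x)$. Testing with $\Gamma_\#Q$ and using \eqref{eq:area}, we obtain
\[
 \E_\sigma(\Gamma_\#Z(x),W')\leq e^{4\theta\sigma_0}\,\E_\sigma(Z(x),W).
\]
This proves the claim, and with it the lemma.
\end{proof}

\subsection{Conclusion of the proofs}
\begin{proof}[Proof of Proposition~\ref{prop:deformation}]
Write $G_t=G^x_t$ for the flow of Lemma~\ref{lem:flow}. For $0\leq l\leq J$ let $X_l$ be the set of points $y$ for which $l$ is the least index
with $|u_l(y)|\geq\frac14$. Let $X_\infty$ be the rest of $X$. The homotopy $F_x$ has two parts, which we concatenate and reparametrize to
$[0,1]$. The first part passes linearly through the maps $f_{-1},f_0,\dots,f_J$. The second part is
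\[
 (t,y)\mapsto A_{\omega_0(\xi_0/a_0)}\circ\dots\circ A_{\omega_J(\xi_J/a_J)}(y),\qquad\text{where }\xi=G_t(\varphi(y)),\ 0\leq t\leq t_*.
\]
By \eqref{eq:omega-lip} and \eqref{eq:A-lip}, both parts are continuous families of Lipschitz maps.

By Lemma~\ref{lem:trajectories}, the point $\varphi(y)$ does not move if $y\in X_\infty$, and it moves along a path of length at most $a_l/500$
if $y\in X_l$. So the second part equals $f_J(y)$ for $y\in X_\infty$. By \eqref{eq:omega-loc} it equals $\psi(G_t(\varphi(y)))$ for all other $y$.
As $m$ is a constant depending only on $k$, Lemma~\ref{lem:return} gives (i).

Let $Z\in\I_k(X)$. By \eqref{eq:homotopy} and Lemma~\ref{lem:return}(i), the first part sweeps out a current of mass at most
\[
 C\sum_js_j(j+1)^k\,\M(Z)\leq C\,\M(Z).
\]
In the second part, $Z\rstr X_\infty$ contributes nothing. By \eqref{eq:area}, the current $G_\#([0,t_*]\times\varphi_\#(Z\rstr X_l))$ has mass
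at most $Ca_l\|Z\|(X_l)$. It is concentrated on an open set on which $\psi$ is locally $C(l+1)^2$-Lipschitz, by Lemma~\ref{lem:return}(ii).
The second part thus sweeps out mass at most
\[
 C\sum_l(l+1)^{2k+2}a_l\,\|Z\|(X_l)\leq C\,\M(Z).
\]
This proves (ii).

Finally let $x\in P_0$, and put $f:=F_x(1,\cdot)$ and $\bar f:=\psi\circ G_{t_*}\circ\varphi$. These maps agree outside $X_\infty$, in particular
on $\spt T^\flat$. Hence
\[
 f_\#T(x)=\bar f_\#T(x)+\partial\big(\bar f_\#(Q^\flat\rstr X_\infty)-f_{J\#}(Q^\flat\rstr X_\infty)\big).
\]
The cycle $G_{t_*\#}\varphi_\#T(x)$ is supported in $B_H$. By Lemma~\ref{lem:flow} and nearest point projection, it has a filling in $B_H$ of
mass at most $C4^{-N}$. Lemma~\ref{lem:return} now gives
\[
 \Fill(f_\#T(x))\leq C\big(16^J(1+\diam X)\big)^{k+1}(4^{-N}+\delta).
\]
Since $\delta\leq4^{-N}=64^{-(k+1)J}$, the right side is less than $\varepsilon$ for large $J$.
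\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A complete metric space $X$ with a conical bicombing admits a barycenter map, that is, a $1$-Lipschitz retraction from its $1$-Wasserstein
space of Radon probability measures onto the Dirac masses; see \cite[Section 2]{Basso}. By Kantorovich duality, this Wasserstein space is
isometric to a closed convex subset of a Banach space. Fillings can be pushed forward by the retraction. We may thus assume that $X$ is
itself a closed convex subset of a Banach space.

Let $p:=\dim P$. For $i\in\Z$ put $P^i:=\{x:\M(T(x))\leq2^{ik}\}$ and $\varepsilon_i:=2^{i(k+1)}/(p+1)$. The radial retraction $\pi_D$ of $X$
onto $X\cap B(o,D)$ is $2$-Lipschitz. As $D\to\infty$, the equicontinuous functions $x\mapsto\Fill(T(x)-\pi_{D\#}T(x))$ tend to zero
pointwise, hence uniformly. Choose $D$ such that they are less than $\varepsilon_i/2$. Apply Proposition~\ref{prop:deformation} to
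$\pi_{D\#}T$ with $m=2^{(i+1)k}$ and $\varepsilon=\varepsilon_i/2$, and put
\[
 S_i(x):=-F_{x\#}\big([0,1]\times\pi_{D\#}T(x)\big).
\]
Then $S_i$ is continuous and $\M(S_i(x))\leq C_12^i\,\M(T(x))$ on $P$, with $C_1=C_1(k)$. The open set
\[
 U_i:=\big\{x:\Fill(T(x)-\partial S_i(x))<\varepsilon_i,\ \F(S_i(x))<2C_12^{i(k+1)}\big\}
\]
contains the compact set $P^i$. On $U_i$ we have $\Fill(T(x))\leq C2^{i(k+1)}$.

By compactness there is $i_1$ such that the sets $U_i$ with $i\leq i_1$ cover $P$. For these $i$ choose continuous $\chi_i:P\to[0,1]$, vanishing
outside $U_i$ and equal to $1$ near $P^i$, such that $\max_i\chi_i=1$. Put $\tau_i:=\sup_{l\leq i}\chi_l$. Near a point where $T(x)\neq0$, only
finitely many $\chi_l$ are non-zero. At such points define
\[
 S'(x):=\sum_{i\leq i_1}\big(h_{\tau_i(x)\#}-h_{\tau_{i-1}(x)\#}\big)S_i(x),
\]
and let $S'(x):=0$ where $T(x)=0$. The term with index $i$ vanishes outside $U_i$, and near $P^l$ all terms with $i>l$ vanish. So
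$\F(S'(x))\leq C2^{l(k+1)}$ near $P^l$. This shows that $S'$ is continuous also at the points where $T(x)=0$.

Suppose $T(x)\neq0$, and let $l$ be the least integer with $x\in P^l$. Then $2^l\leq2\M(T(x))^{1/k}$. The operators in the sum defining $S'(x)$
add up to the identity, so
\begin{align*}
 \M(S'(x))&\leq2C_1\sum_{i\leq l}2^i\,\M(T(x))\leq C\,\M(T(x))^{\frac{k+1}k},\\
 \Fill(T(x)-\partial S'(x))&\leq2\sum_{i\leq l}\varepsilon_i\leq\frac C{p+1}\,\M(T(x))^{\frac{k+1}k}.
\end{align*}
Lemma~\ref{lem:crude} provides a continuous family $S''(x)$ of fillings of $T(x)-\partial S'(x)$ with
$\M(S''(x))\leq C\,\M(T(x))^{(k+1)/k}$. The family $S:=S'+S''$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:waist}]
Let $T:P\to\cyc_k(M)$ be a sweepout with $m:=\sup_x\M(T(x))<\infty$. Let $\iota$ be a $1$-Lipschitz map from $M$ to a finite dimensional normed
space $Y$. Put $r:=Cm^{1/k}$, with the constant of Proposition~\ref{prop:deformation}(i). We claim that, for every $\eta>0$, the class
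$\iota_*[M]$ vanishes in the $(r+2\eta)$-neighborhood of $\iota(M)$.

Choose a compact polyhedron $K$ which lies between the $(r+\eta)$-neighborhood and the $(r+2\eta)$-neighborhood of $\iota(M)$, and a ball
$X\supset K$. By the variational argument in the proof of \cite[Lemma 3.4]{Wenger}, every cycle $R$ in $X$ has fillings $S$, of mass arbitrarily
close to $\Fill(R)$, such that $\|S\|(B(y,s))\geq cs^{k+1}$ whenever $y\in\spt S$ and $B(y,s)$ misses $\spt R$. Such a filling lies within distance
$C\,\M(S)^{1/(k+1)}$ of $\spt R$. Consequently, if $R$ is supported in the closed $r$-neighborhood of $\iota(M)$ and $\Fill(R)$ is small, then its
filling volumes in $X$ and in $K$ agree.

Apply Proposition~\ref{prop:deformation} to $\iota_\#T$. By the previous paragraph, $(x,t)\mapsto F_x(t,\cdot)_\#\iota_\#T(x)$ is a homotopy in
$\cyc_k(K)$. For small $\varepsilon$ it ends at a family whose filling volumes in $K$ are less than $\varepsilon$, and whose gluing homomorphism
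is therefore zero. Hence $\iota_*T_*=0$ as a map to $H_*(K;\Z)$. Since $[M]$ lies in the image of $T_*$, the claim follows.

For (ii), let $\iota$ be the inclusion of the unit sphere in $Y$. Its fundamental class is non-zero in $Y\setminus\{0\}$, so $r\geq1$.

For (i), let $A\subset M$ be a finite $\eta$-net, $Y:=\ell^\infty(A)$ and $\iota(y):=d(y,\cdot)|_A$. Choose a map $M\to A$ which moves no point by
more than $\eta$. Precomposition with it is a $1$-Lipschitz map $Y\to\ell^\infty(M)$ which takes $\iota(y)$ to within distance $\eta$ of
$d(y,\cdot)$. The claim therefore gives $\FillRad(M)\leq r+3\eta$. Letting $\eta\to0$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHK} A.~Akopyan, A.~Hubard, R.~Karasev, \emph{Lower and upper bounds for the waists of different spaces},
Topol. Methods Nonlinear Anal. 53 (2019), 457--490.

\bibitem{Almgren} F.~Almgren, \emph{The homotopy groups of the integral cycle groups}, Topology 1 (1962), 257--299.

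\bibitem{AK} L.~Ambrosio, B.~Kirchheim, \emph{Currents in metric spaces}, Acta Math. 185 (2000), 1--80.

\bibitem{Basso} G.~Basso, \emph{Extending and improving conical bicombings}, Enseign. Math. 70 (2024), 165--196.

\bibitem{BCG} G.~Besson, G.~Courtois, S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure
strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem{FF} H.~Federer, W.~Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960), 458--520.

\bibitem{Gromov} M.~Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983), 1--147.

\bibitem{Guth-minimax} L.~Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009), 1917--1987.

\bibitem{Guth-balls} L.~Guth, \emph{Volumes of balls in large Riemannian manifolds}, Ann. of Math. 173 (2011), 51--76.

\bibitem{GL} L.~Guth, Y.~Liokumovich, \emph{Parametric inequalities and Weyl law for the volume spectrum}, arXiv:2202.11805.

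\bibitem{Klartag} B.~Klartag, \emph{Convex geometry and waist inequalities}, Geom. Funct. Anal. 27 (2017), 130--164.

\bibitem{Lytchak} A.~Lytchak, \emph{Euclidean filling inequalities in CAT(0) spaces}, arXiv:2611.13159.

\bibitem{MS} J.~Michael, L.~Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$},
Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem{OpenAI} OpenAI, \emph{Sharp integral fillings in CAT(0) spaces}, preprint (2026), github.com/openai/math.

\bibitem{Pitts} J.~Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.

\bibitem{Staffa} B.~Staffa, \emph{Weyl law for 1-cycles}, arXiv:2410.23192.

\bibitem{Wenger} S.~Wenger, \emph{Isoperimetric inequalities of Euclidean type in metric spaces}, Geom. Funct. Anal. 15 (2005), 534--554.
Numbered references are to the arXiv version of June 2003.

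\bibitem{Weyl} \emph{Weyl law for the $p$-width of $k$-cycles}, preprint (2026), arXiv:2612.08553.

\end{thebibliography}

\end{document}
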